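# Vanishing Viscosity Limit for Self-Similar Potential Flow and Shock Reflection by a Wedge of Any Angle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-dimensional Riemann problem for the potential flow of a polytropic gas with $1<\gamma<2$, in the plane or in a sector with slip walls. We prove that all scale-invariant data with bounded density and velocity admit a global self-similar entropy solution. In particular, the shock reflection problem has such a solution for every wedge angle and every shock strength, including the range beyond detachment. The solution is a vanishing viscosity limit, and the compactness argument allows stagnation, vacuum and unbounded flow angles.

## 1. Introduction

Following the experiments of Mach, von Neumann asked what flow develops when a plane shock hits a wedge. A standard model for this question is the potential flow system
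$$\rho_t+\operatorname{div}(\rho\nabla\Phi)=0,\qquad \Phi_t+\tfrac12|\nabla\Phi|^2+\tfrac12\rho^{\gamma-1}=0, \tag{1.1}$$
where $\rho$ is the density, in suitable units, and $\Phi$ is the velocity potential. The gas fills a region $\Lambda$, which is the plane or an open sector with vertex at the origin. We impose
$$(\rho,\Phi)|_{t=0}=(\rho_0,\Phi_0),\qquad \rho\nabla\Phi\cdot\mathbf n|_{\partial\Lambda}=0, \tag{1.2}$$
with $\rho_0$ homogeneous of degree zero and $\Phi_0$ homogeneous of degree one. One then looks for $\rho=\rho(\xi)$ and $\Phi=t(\varphi(\xi)+\frac12|\xi|^2)$, where $\xi=x/t$. This leads to the mixed-type equation
$$\operatorname{div}(\rho\nabla\varphi)+2\rho=0,\qquad \rho^{\gamma-1}=-2\varphi-|\nabla\varphi|^2. \tag{1.3}$$

Chen and Feldman [5, 6] constructed regular reflections for all wedge angles between the detachment angle and $\pi/2$. Related free boundary methods cover supersonic flow onto a ramp [1, 11] and a class of four-shock Riemann problems [3]. Serre [18] obtained global solutions for the Chaplygin gas. All these constructions rely on knowing the wave pattern in advance. Below the detachment angle the pattern is known only from asymptotics [15] and computations, which suggest whole sequences of shocks and supersonic patches [22]. To our knowledge no global existence theorem is available in that range, or for general Riemann data; see the survey [2].

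In this paper we prove existence without identifying the pattern. Our argument resembles in outline the strategy that Marroquin [13], building on Chen and Perepelitsa [8], used for short wave–long wave interactions in magnetohydrodynamics. That strategy needs no invariant regions. One dissipation estimate, completed by a bound for the derivatives it misses, controls a family of entropies that are regular at vacuum. Coupling terms are treated as perturbations, and a higher integrability estimate for the pressure rules out concentration, an idea we adapt in Section 6.2. Here a change of unknown turns (1.3) into the steady flow equation with a coupling term of lower order.

Compensated compactness for steady flow goes back to Morawetz [14, 16]. Her framework excludes stagnation and vacuum and assumes bounded flow angles. Chen, Slemrod and Wang [9] still exclude stagnation, and Chen, Giron and Schulz [7] treat supersonic flow with vacuum for $\gamma=3$. These hypotheses fail for (1.3), since even a uniform state has a point where $\nabla\varphi=0$. We therefore use only entropies that are regular at stagnation, and recover the others by analytic continuation in their order. The dissipation estimate, and the behaviour at infinity, come from the Gauss–Bonnet formula on the level curves of $\varphi$.

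Section 2 contains the statements. In Section 3 we solve a viscous problem. Section 4 treats the entropies of the limit equations and the reduction of Young measures. The uniform estimates are in Section 5, and the passage to the limit is in Section 6.

## 2. Main results

Throughout, $1<\gamma<2$, $\beta=1/(\gamma-1)>1$ and $\kappa=\beta/(\beta-1)$. We write $u^\perp=(-u_2,u_1)$ and $u\wedge v=u_1v_2-u_2v_1$, extended bilinearly to $\mathbb C^2$. Set
$$b=\sqrt{-2\varphi},\quad u=-\nabla b=q(\cos\theta,\sin\theta),\quad y=1-q^2,\quad r=r(q)=y^\beta .$$
Then $\nabla\varphi=bu$ and $\rho=b^{2\beta}r$. Where $b>0$, equation (1.3) reads
$$\operatorname{div}(ru)=rf,\qquad f=\frac{(2\beta+1)q^2-2}{b}. \tag{2.1}$$
The Mach number is given by $M^2=-qr'/r=2\beta q^2/y$, and equals one at a speed $q_{cr}\in(0,1)$. Let
$$\mu(q)=\int_{q_{cr}}^q\frac{dq'}{q'\,r(q')}.$$

**Definition 2.1.** A pair $(\rho,\varphi)$, with $\rho\ge0$ and $\varphi$ locally Lipschitz on $\overline\Lambda$, is a *self-similar entropy solution* of (1.1), (1.2) if the following hold.

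1. $\rho^{\gamma-1}=-2\varphi-|\nabla\varphi|^2$ a.e., and $\int_\Lambda\rho(\nabla\varphi\cdot\nabla\eta-2\eta)=0$ for all compactly supported Lipschitz functions $\eta$ on $\overline\Lambda$.
2. As $t\to0$, $\rho(t)\to\rho_0$ and $\Phi(t)\to\Phi_0$ in $L^1_{loc}(\overline\Lambda)$, and $\nabla\Phi(t)\to\nabla\Phi_0$ in $L^2_{loc}(\overline\Lambda)$.
3. On every open subset of $\{b>0\}$ where $u\cdot\mathbf e\ge c>0$ a.e. for a constant vector $\mathbf e$,
$$\operatorname{div}\big((r\mu-1)u+\theta u^\perp\big)\ge r\mu f. \tag{2.2}$$
Here $\theta$ is a continuous branch of the angle on that half-plane of velocities.
4. At every approximate jump point of $\nabla\varphi$ with nonzero mass flux $\rho\nabla\varphi\cdot\mathbf n$, the density increases in the direction of that flux.

Condition 4 is the entropy condition of [5, 6]. The field in (2.2) is the special entropy of steady flow used in [7, 9].

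**Theorem 2.1.** *Let $1<\gamma<2$, and let $\Lambda$ be the plane or a sector of any opening in $(0,2\pi)$. Let $\rho_0\ge0$ be bounded and homogeneous of degree zero, and let $\Phi_0$ be Lipschitz and homogeneous of degree one. Then (1.1), (1.2) has a self-similar entropy solution.*

**Corollary 2.1.** *For every half-angle $\theta_w\in(0,\pi/2)$ and every incident shock strength, the problem of shock reflection by a wedge has a self-similar entropy solution.*

This is the case $\Lambda=\{\theta_w<\arg x<\pi\}$, with $\Phi_0=v_1\min(x_1,0)$ and $\rho_0$ constant on each side of $\{x_1=0\}$. Sectors wider than $\pi$ give the same conclusion for Lighthill's problem of diffraction by a convex corner.

We do not prove uniqueness, describe the wave pattern, or show that the disturbed region is bounded. The assumption $\gamma<2$ is used in the estimates at infinity.

## 3. Existence of viscous solutions

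If $\Lambda$ is a sector, we glue two copies along their sides and extend the data evenly. In all cases we obtain a flat cone with polar angle $\vartheta\in\mathbb R/\omega\mathbb Z$, where $\omega=2\pi$ for the plane. An even solution on the cone restricts to a solution in the sector, and everything below preserves evenness. Write
$$\Phi_0=|\xi|g(\vartheta),\qquad \bar b=|\xi|-g(\vartheta),\qquad \Omega_R=\{\bar b<R\}.$$

Until Section 6.3, $g$ and $\rho_0>0$ are smooth. Constants $C$ depend only on $\gamma$, $\omega$ and a bound for $\|g\|_{W^{1,\infty}}+\|\rho_0\|_{L^\infty}$. The radius $R$ is large, and $\varepsilon$ is small in terms of $R$ and the data. In the viscous problem we replace $\{|\xi|<\varepsilon\}$ by a rescaled copy of a fixed smooth, rotationally symmetric cap. Its curvature has one sign and total integral $2\pi-\omega$.

The unknowns are $b$ and $s>0$. Put $u=-\nabla b$, $q=|u|$, and
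$$r=1-e^{-s},\qquad Q=(1-r^{\gamma-1})^{1/2},\qquad f=\frac{(2\beta+1)Q^2-2}{B(b)}.$$
Here $B\ge\varepsilon/2$ is smooth and $B(b)=b$ for $b\ge\varepsilon$. Note that $r=r(Q)$. We consider
$$\varepsilon\operatorname{div}u=q^2-Q^2,\qquad \operatorname{div}(ru-\varepsilon\nabla s)=rf-\varepsilon s\quad\text{in }\Omega_R, \tag{3.1}$$
$$b=R,\qquad (ru-\varepsilon\nabla s)\cdot\mathbf n=j\,\sigma(s)\quad\text{on }\partial\Omega_R. \tag{3.2}$$
In (3.2), $\mathbf n$ is the inner normal and $j=R^{-2\beta}\rho_0$. The cutoff $\sigma\in[0,1]$ is smooth, equal to $1$ for $s\le1$ and to $0$ for $s\ge2$. The first equation is a viscous Bernoulli law of the kind studied by Gamba and Morawetz [12].

**Lemma 3.1.** *Problem (3.1), (3.2) has a smooth solution with*
$$q\le C,\qquad 0<s\le C|\log\varepsilon|.$$
*At distance at least $\varepsilon$ from the boundary, $\varepsilon|\nabla s|\le Cs$. Moreover $q>0$ on $\partial\Omega_R$, and $\Delta b>0$ at every critical point of $b$.*

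*Proof.* Extend $r$ by zero for $s\le0$. Given $\tilde s\in C(\overline\Omega_R)$, form $\tilde r,\tilde Q$ and solve $\varepsilon^2\Delta w=\tilde Q^2w$ with $w=1$ on the boundary. Then $0<w\le1$, and $b=R+\varepsilon\log w$ solves the first equation with $\tilde Q$. Harnack's inequality and the interior and boundary gradient estimates at scale $\varepsilon$ give $q\le C$.

Next define $s$ by
$$\varepsilon\int(s\eta+\nabla s\cdot\nabla\eta)=\int\tilde r(u\cdot\nabla\eta+\tilde f\eta)+\oint j\sigma(\tilde s)\eta\quad\text{for all }\eta\in H^1.$$
The data are bounded independently of $\tilde s$, so $s$ stays in a bounded set of $W^{1,4}$. Schauder's theorem gives a fixed point. Testing with $\min(s,0)$ shows $s\ge0$. The strong maximum principle and $j>0$ give $s>0$, and smoothness follows. Hopf's lemma for $w$ gives $q>0$ on the boundary. At a critical point, $\varepsilon\Delta b=Q^2>0$.

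A maximum of $s$ with $s\ge2$ is not on the boundary, where it would satisfy $\varepsilon\nabla s\cdot\mathbf n=rq>0$. At an interior maximum, $\varepsilon s\le rf+Q^2/\varepsilon$. For large $s$ we have $f<0$ and $Q^2\le Ce^{-s}$, whence $s\le C|\log\varepsilon|$. Finally,
$$\varepsilon^2\Delta s=\varepsilon(1-r)u\cdot\nabla s+r(q^2-Q^2)-\varepsilon rf+\varepsilon^2s .$$
Since $r\le s$, this is a linear equation for $s$ with bounded coefficients at scale $\varepsilon$. Hence $\varepsilon|\nabla s|\le Cs$. ∎

## 4. Limit equations

### 4.1. Entropies

For $\operatorname{Re}n>-1$ let $\mathsf a+\mathsf b=n-\beta$ and $\mathsf a\mathsf b=-\beta n(n+1)/2$. Chaplygin's functions are
$$Y_n=q^n\,{}_2F_1(\mathsf a,\mathsf b;n+1;q^2),\qquad X_n=Y_n-\beta q^{n+2}\,{}_2F_1(\mathsf a+1,\mathsf b+1;n+2;q^2).$$
Both series converge absolutely at $q=1$. Thus $q^{-n}X_n$ and $q^{-n}Y_n$ are holomorphic in $n$ with values in $C[0,1]$. The hypergeometric equation gives
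$$qY_n'=nX_n,\qquad q(X_n/r)'=n(1-M^2)Y_n/r. \tag{4.1}$$
Consequently
$$X_nY_{-n}+Y_nX_{-n}=2r\qquad(|\operatorname{Re}n|<1). \tag{4.2}$$
The function $a_n=(X_n+nY_n)/r$ satisfies $da_n=n(Y_n+nX_n)\,d\mu$. Near $q=1$ we have $|\mu|\le Cr^{\gamma-2}\le Cr^{(\gamma-3)/2}$, so
$$|a_n|\le C_nq^{\operatorname{Re}n}r^{(\gamma-3)/2},\qquad X_n(1)=-nY_n(1). \tag{4.3}$$

We use the entropies
$$\Sigma_n=e^{in\theta}(X_nu-iY_nu^\perp).$$
The first is $\Sigma_0=ru-iu^\perp$. For $n=1$ we have $Y_1=(1-y^{\beta+1})/((\beta+1)q)$ and $a_1=2q$. Up to a constant, the real and imaginary parts of $\Sigma_1/2$ are the rows of the momentum flux
$$T=ru\otimes u+pI,\qquad p=\frac{y^{\beta+1}}{2\beta+2},\qquad \det T\ge p^2 .$$

To allow unbounded angles, let $\widehat{\mathbb Q}$ be the compact group of characters $\chi:\mathbb Q\to S^1$. An angle $\theta\in\mathbb R$ is identified with $\chi(n)=e^{in\theta}$. Our state space is $[0,1]\times\widehat{\mathbb Q}$, with $\{q=0\}$ collapsed to a point. On it we define $u$, and $\Sigma_n$ for rational $n\ge0$, by writing $\chi(n)$ for $e^{in\theta}$.

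### 4.2. Reduction of the Young measure

We need a variant of Raikov's theorem on analytic characteristic functions.

**Lemma 4.1.** *Let $\mathfrak m$ be a finite positive measure on $[0,1]\times\mathbb R$. Let $W(q,j)$ be holomorphic in $|j|<\delta$, with $|W|\le C_0$ and $\operatorname{Re}W\ge c>0$. Suppose that $F(j)=\int W(q,j)e^{ij\theta}d\mathfrak m$ agrees, for small real $j$, with a function holomorphic in $|j|<\delta$. Then $\int e^{\eta|\theta|}d\mathfrak m<\infty$ for some $\eta=\eta(\delta,c,C_0)>0$.*

*Proof.* Apply the central difference quotient of order $2k$ and small step $\tau$ to $We^{ij\theta}$ at $j=0$. Put $S=|2\sin(\tau\theta/2)|/\tau$. By the discrete Leibniz rule and Cauchy's estimates, $(-1)^k$ times the real part of the result is at least
$$cS^{2k}-C_0\sum_{l=1}^{2k}(4k/\delta)^lS^{2k-l}\ \ge\ \tfrac c2S^{2k}-(C_1k)^{2k},$$
where $C_1=C_1(\delta,c,C_0)$. Integrate and let $\tau\to0$. Fatou's lemma gives
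$$\tfrac c2\int\theta^{2k}d\mathfrak m\le|F^{(2k)}(0)|+(C_1k)^{2k}\int d\mathfrak m.$$
Now sum the series for $\cosh\eta\theta$. ∎

**Proposition 4.1.** *Let $\nu$ be a probability measure on the state space, with averages $\langle\cdot\rangle$. Suppose that*
$$\langle\Sigma\wedge\Sigma'\rangle=\langle\Sigma\rangle\wedge\langle\Sigma'\rangle \tag{4.4}$$
*for all $\Sigma,\Sigma'$ among $\Sigma_n,\overline\Sigma_n$, where $n=0$ or $n\ge1$ is rational. Then $u$ is constant $\nu$-a.e.*

*Proof.* **Step 1: a kernel of rank two.** For rational $n,m>-1$ set
$$h(n,m)=\big\langle q^2\chi(n-m)(X_nY_m+Y_nX_m)\big\rangle ,\qquad A_n=\langle\Sigma_n\rangle .$$
For $n,m\ge1$, (4.4) says that $h(n,m)=-iA_n\wedge\overline A_m$. On that range the Hermitian kernel $h$ therefore has rank at most two, and its principal $2\times2$ minors are nonpositive.

For fixed rational $j,l$, the function $z\mapsto h(z+j,z+l)$ extends holomorphically to $\operatorname{Re}z+\min(j,l)>-1$. Hence all $3\times3$ minors vanish on the whole range $n,m>-1$.

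The sign of the $2\times2$ minors also persists. If one principal minor were positive, $h$ would be semidefinite. The principal minors with indices $\ge1$ would then vanish, and by continuation so would all of them. In particular,
$$h(0,0)h(n,n)\le|h(n,0)|^2. \tag{4.5}$$

**Step 2: the angle is real.** Let $Z=\langle rq^2\rangle$, $\phi(n)=\langle1_{\{q=1\}}\chi(n)\rangle$ and $\mathbf c=\frac12(1,i)$. By (4.3), the set $\{q=1\}$ contributes to $A_n$ the amount
$$-Y_n(1)\big[(n+1)\phi(n-1)\mathbf c+(n-1)\phi(n+1)\overline{\mathbf c}\big]. \tag{4.6}$$
We use Bochner's theorem in the following form. A positive measure on $\widehat{\mathbb Q}$ whose Fourier transform is continuous at $0\in\mathbb Q\subset\mathbb R$ is carried by $\mathbb R$.

Suppose first that $Z=0$, so that $q\in\{0,1\}$. For rational $n\ge1$ with $Y_n(1)\ne0$, relation (4.4) for $\Sigma_n,\overline\Sigma_n$ reads
$$4n\phi(0)=(n+1)^2|\phi(n-1)|^2-(n-1)^2|\phi(n+1)|^2 .$$
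Taking $n=1$ gives $\phi(0)\in\{0,1\}$. If $\phi(0)=0$, then $u=0$. Otherwise, letting $n\downarrow1$ shows that $|\phi|^2$ is continuous. The zeros of $Y_n(1)$ are isolated, so the identity holds at $n=2$. It then says that
$$8-9\cos x+\cos3x=4(1-\cos x)^2(2+\cos x)$$
has mean zero, where $x$ is the angle between two independent samples of $u$. Thus $u$ is constant.

From now on $Z>0$. Since $Z=\langle ru\rangle\wedge\langle u^\perp\rangle$, these two vectors are independent. As $n\to0$ we have $h(n,n)\to2Z$ and $h(n,0)-2\langle rq^2\chi(n)\rangle\to0$. So (4.5) gives $|\langle rq^2\chi(n)\rangle|\to Z$. By Bochner's theorem, applied to the quotient of two independent samples, $\chi$ lies in a single coset $\chi_0\mathbb R$ on $\{0<q<1\}$. Choose $\chi_0$ with $\chi_0(1)=1$ and divide by it. This preserves $u$ and (4.4).

Now let $n\downarrow1$ in $\langle\Sigma_n\wedge ru\rangle=A_n\wedge\langle ru\rangle$. All contributions from $\{q<1\}$ are continuous in $n$, and $Y_1(1)\,\mathbf c\wedge\langle ru\rangle\ne0$. Hence (4.6) gives $\phi(n-1)\to\phi(0)$, and the vacuum part is carried by $\mathbb R$ too.

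We may therefore regard $\nu$ as a measure on $[0,1]\times\mathbb R$. By continuity, (4.4) holds for real $n\ge1$, and $h$ has rank at most two on $(-1,\infty)^2$.

**Step 3: analyticity.** Let $k\in\{1,2\}$ be the rank of $h$. Write $h(n,m)=\mathsf p(n)\mathsf q(m)$, with continuous row and column vectors of length $k$. Choose $j_a,l_c$, for $1\le a,c\le k$, with $\det h(j_a,l_c)\ne0$. By analyticity along diagonals we may take them positive.

Let $\mathsf M(z)$ have rows $\mathsf p(z+j_a)$, and let $\mathsf N(z)$ have columns $\mathsf q(z+l_c)$. The matrix $\mathsf M(z+j)\mathsf N(z)$ is holomorphic in $z$ and continuous in $j$. So there are $n_0<0$, arbitrarily close to zero, at which $\mathsf M\mathsf N$ is invertible. Near such a point, $\mathsf C(z,j)=\mathsf M(z+j)\mathsf M(z)^{-1}$ extends holomorphically in $z$.

Take a smooth probability density $\psi$ with small support, and put $\mathsf C_\psi=\int\psi(j)\mathsf C(z,j)\,dj$. This matrix is close to the identity. The function $\mathsf M_\psi=\int\psi(j)\mathsf M(z+j)\,dj=\mathsf C_\psi\mathsf M$ solves
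$$\mathsf M_\psi'=-\mathsf C_{\psi'}\mathsf C_\psi^{-1}\mathsf M_\psi ,$$
an equation with analytic coefficients. Hence $\mathsf M$ is analytic near $n_0$, and so is $\mathsf N$. Since $\mathsf p\mathsf N$ and $\mathsf M\mathsf q$ are analytic, $h$ is analytic near $(n_0,n_0)$.

**Step 4: exponential moments.** Put $w(q;n,m)=q^{-n-m}(X_nY_m+Y_nX_m)$. For $n=\tau+it$, (4.2) and (4.3) give
$$w(q;n,\bar n)=2r+\tau w_1(q,t)+O(\tau^2),\qquad w_1(1,t)=-2|Y_{it}(1)|^2 .$$
Here $Y_{it}(1)\ne0$. For $t=0$ this is clear. For $t\ne0$, the conjugate functions $Y_{\pm it}$ span the solutions of a second order equation, and the solution $U_t$ of Step 5 does not vanish at $q=1$. It follows that
$$\min_{0\le q\le1}w(q;n,\bar n)>0\quad\text{for bounded }t\text{ and small }\tau<0. \tag{4.7}$$

Let $\mathcal C$ be the interior of the convex set
$$\{n:\ \operatorname{Re}n>-1,\ \langle|q^{1+n}e^{in\theta}|^2\rangle<\infty\}.$$
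It is invariant under translations to the right. Apply Lemma 4.1 to $h(n_0+j,n_0-j)$, using Step 3 and (4.7). This gives $0\in\mathcal C$. The map $n\mapsto\Sigma_n\in L^2(\nu)$ is holomorphic on $\mathcal C$, so (4.4) holds for all indices in $\mathcal C$.

By (4.4), $A_n$ is a fixed linear combination of $\langle\Sigma_n\wedge ru\rangle$ and $\langle\Sigma_n\wedge u^\perp\rangle$. Therefore $A_n$ extends holomorphically to $2\mathcal C\cap\{\operatorname{Re}n>-1\}$.

We claim that $i\mathbb R\subset\mathcal C$. Otherwise there is $it_0\in\partial\mathcal C$, and $A_n$ is holomorphic near $it_0$. For small $\tau<0$, the line $\operatorname{Re}n=\tau$ leaves $\mathcal C$ at a point $n_*$ close to $it_0$. For $n\in\mathcal C$ on this line and small real $j$,
$$\big\langle|q^{1+n}e^{in\theta}|^2\,w(q;n+j,\bar n-j)\,e^{2ij\theta}\big\rangle=-iA_{n+j}\wedge\overline{A_{n-j}} .$$
By (4.7), Lemma 4.1 applies with an exponent $\eta$ that is uniform as $n\to n_*$. So the convex set contains a point of the line beyond $n_*$. Then $n_*\in\mathcal C$, a contradiction.

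**Step 5: the angle is constant.** Introduce the variable $z$ by $dz=r\,dq/q$, with $z=0$ at $q_{cr}$ and $z=z_1$ at $q=1$. Dots denote derivatives in $z$. Put
$$K=(M^2-1)/r^2,\qquad P(q)=\int_0^{z}\sqrt{K_+}\,dz'.$$
The function $P$ is bounded, and $K$ is increasing on $(0,z_1)$. By Step 4 with $n=\pm it$, relation (4.4) holds for all the real entropies
$$E_t^\pm[Y]=e^{\pm t\theta}\big(Yu^\perp\mp t^{-1}r\dot Yu\big),\qquad \ddot Y=t^2KY,\quad t>0.$$
We let $t\to\infty$, using exponential entropies as in DiPerna [10] and Wronskians as in Morawetz [16].

Let $U_t$ be the solution with $U_t(0)=1$ and $\dot U_t(0)=0$. For $z>0$, the function $k_t=\dot U_t/(tU_t)$ solves $\dot k_t=t(K-k_t^2)$. Thus $k_t$ is increasing in $z$, $0\le k_t\le\sqrt K$, and $k_t\to\sqrt K$ pointwise. It follows that $U_t=e^{tP+o(t)}$ uniformly on $[0,z_1]$. Also $r\dot U_t\le Ct^2U_t$, because $\int_0^zK\le1/(rq)$.

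A second solution is $V_t=U_t\int_z^{z_1}U_t^{-2}$ for $z\ge0$, continued to $z<0$ by the equation. It satisfies $\dot U_tV_t-U_t\dot V_t=1$, and $|V_t|+|\dot V_t|\le C/U_t$ for $z\geq0$.

On $z\le0$ both solutions and their derivatives are bounded by $e^{o(t)}$. Indeed, they grow at most by $e^{C\delta t}$ on $[-\delta,0]$. On $(-\infty,-\delta]$ the energy $\dot Y^2/t^2+|K|Y^2$ changes by a bounded factor. Altogether, on $\{0<q\le1\}$,
$$|E_t^\pm[U_t]|\le q\,e^{\pm t\theta+tP+o(t)},\qquad |E_t^\pm[V_t]|\le q\,e^{\pm t\theta-tP+o(t)}. \tag{4.8}$$

Let $\theta_+$ and $\theta_-$ be the essential supremum and infimum of $\theta$ on $\{0<q<1\}$. On $\{q>0\}$, let $P^*$ and $w_+$ be the essential suprema of $P$ and $\theta+P$, and let $w_-$ be the essential infimum of $\theta-P$.

Write $B_{ac}=\langle E_a\wedge E_c\rangle$. For any four of these entropies, (4.4) implies
$$B_{12}B_{34}=B_{13}B_{24}-B_{14}B_{23}. \tag{4.9}$$
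Take $E_3=E_t^-[U_t]$ and $E_4=E_t^-[V_t]$. Then $E_3\wedge E_4=t^{-1}rq^2e^{-2t\theta}$.

First choose $E_1=E_t^+[U_t]$ and $E_2=E_t^+[V_t]$. By (4.8), the right side of (4.9) is at most $e^{2tP^*+o(t)}$ in modulus. Hence $\theta_+-\theta_-\le P^*$.

Next choose $E_1=E_t^+[U_t]$ and $E_2=E_{t+1}^+[U_{t+1}]$. The right side obeys the same bound, since $\langle q^2e^\theta\rangle<\infty$. For $z\ge0$ we have $E_1\wedge E_2=e^{(2t+1)\theta}q^2rH$, where $H=U_tU_{t+1}(k_{t+1}-k_t)$. Moreover $H(0)=0$ and
$$\dot H=U_tU_{t+1}(K-k_tk_{t+1})\ge U_tU_{t+1}\,\dot k_t/(2t)\ge0 .$$
So $rH\ge0$, and $rH\ge e^{2tP-o(t)}$ at each $q\in(q_{cr},1)$. The same holds at $q=1$, where $rH=U_tU_{t+1}$ by (4.3).

The set $\{q\le q_{cr}\}$ contributes at most $e^{2t\theta_++o(t)}$ to $|B_{12}|$. If $w_+>\theta_+$, it follows that $B_{12}\ge e^{2tw}$ for every $w<w_+$ and all large $t$. Then (4.9) gives
$$w_+\le\theta_-+P^*.$$
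If $w_+=\theta_+$, this inequality was proved by the first choice. Symmetrically, $w_-\ge\theta_+-P^*$.

Since $w_+-w_-\ge2P^*$, we conclude that $\theta_+=\theta_-$. If the vacuum has positive measure, then $P=P^*$ there, and the same two inequalities give $\theta=\theta_+$ on it. Thus $\theta$ is constant on $\{q>0\}$.

**Step 6: the speed is constant.** If $P^*=0$, then $q\le q_{cr}$, and (4.4) gives $\langle rq^2\rangle=\langle rq\rangle\langle q\rangle$. The function $rq$ is strictly increasing on $[0,q_{cr}]$, so $q$ is constant. This is the argument of [4].

If $P^*>0$, pair $E_t^+[U_t]$ with $u^\perp$ to get $\langle qr\dot U_t\,(q-\langle q\rangle)\rangle=0$. We have $|r\dot U_t|\le e^{tP+o(t)}$ uniformly, and $r\dot U_t=e^{tP+o(t)}$ at each $q>q_{cr}$. Letting $t\to\infty$ shows that $\langle q\rangle$ is the essential supremum of $q$. So $q$ is constant. ∎

## 5. Uniform estimates

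In this section $(b,s)$ is given by Lemma 3.1. We write $\mu=\mu(Q)$, $e=u/q$ and $\ell=\log(q/Q)$, and define
$$J=\mu(ru-\varepsilon\nabla s)+(\ell-1)u,\qquad D=\ell\operatorname{div}u-\varepsilon\nabla\mu\cdot\nabla s .$$
Use $r\nabla\mu=\nabla\log Q$ and $\operatorname{div}u=e\cdot\nabla q+q\operatorname{div}e$. Then (3.1) gives
$$\operatorname{div}J+q\operatorname{div}e=D+\mu(rf-\varepsilon s). \tag{5.1}$$
This holds across the critical points of $b$. Indeed, $\nabla^2b\ne0$ there, so they form a null set and $\log q$ is integrable. One may therefore approximate $\log q$ by $\frac12\log(q^2+\delta)$.

Put $\Gamma_0=r^{(\gamma-3)/2}|\nabla s|$. Since $-d\mu/ds$ is comparable to $r^{\gamma-3}$,
$$D\ge c\big(\varepsilon^{-1}(q-Q)^2+\varepsilon(\operatorname{div}u)^2+\varepsilon\Gamma_0^2\big). \tag{5.2}$$
We also note three bounds:

- $J+\varepsilon\mu\nabla s=(r\mu-\log Q+\log q-1)u$ is bounded, and $r\mu-\log Q$ is continuous on $[0,1]$.
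- $|\varepsilon\mu\nabla s|\le C\varepsilon|\log\varepsilon|\,\Gamma_0$.
- $\mu(rf-\varepsilon s)\ge-C/b-C\varepsilon$ where $b\ge\varepsilon$, because $\mu f>0$ for small $Q$.

The function $b$ has no interior local maximum. So for a regular value $l<R$, the set $\{b<l\}$ consists of $N(l)$ discs. By Gauss–Bonnet, the total geodesic curvature of its boundary is
$$\mathcal T(l)=2\pi N(l)-\int_{\{b<l\}}\text{curvature}.$$
Thus $\mathcal T\ge0$ and $2\pi N\le\mathcal T+2\pi$. Also $\mathcal T\ge\min(\omega,2\pi)$ if the set is nonempty, and $\mathcal T\ge\omega$ if it contains the cap.

Multiply (5.1) by $\zeta(b)$, where $\zeta$ is Lipschitz and vanishes for $b\le\varepsilon$. The coarea formula gives
$$\int\zeta(b)\big(D+\mu(rf-\varepsilon s)\big)-\int\zeta'(b)\,J\cdot u+\int_0^R\zeta\,\mathcal T\,dl=-\zeta(R)\oint J\cdot\mathbf n. \tag{5.3}$$

Fix $0<\alpha<\min(\frac12,\beta-1)$. For $\lambda>0$ set
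$$I_\lambda^\varepsilon=\int(b-\lambda)_+D+\int_\lambda^R(l-\lambda)(\mathcal T-\omega)_+\,dl,\qquad E_0=\frac12\int(g'^2-\kappa\rho_0^{\gamma-1})\,d\vartheta .$$

**Lemma 5.1.** *We have*
$$-\oint J\cdot\mathbf n\le\omega R+\int g\,d\vartheta+\frac{E_0}R+CR^{-1-2\alpha}. \tag{5.4}$$
*For fixed $R$ and $\lambda>0$, $I_\lambda^\varepsilon$ is bounded as $\varepsilon\to0$.*

*Proof.* On the boundary, $-J\cdot\mathbf n=q(1-\ell)-\mu j\sigma\le Q-\mu j\sigma$. For $s\le1$ and $y=1-Q^2$,
$$1-Q+\mu j\ge\frac y2+\frac{jy^{1-\beta}}{2(\beta-1)}-Cj\ge\frac\kappa2j^{1/\beta}-Cj .$$
For $s\ge1$, the quantity $1-Q+\mu j\sigma$ has the same lower bound, because $j$ is small. The length of the boundary is at most $\int(R+g+g'^2/(2(R+g)))\,d\vartheta$. This proves (5.4).

Now take $\zeta=(b-\lambda/2)_+^2$ in (5.3). The term $\zeta'\varepsilon\mu\,u\cdot\nabla s$ is absorbed by $\zeta D$, since $\zeta'^2=4\zeta$. All the terms not containing $D$ or $\mathcal T$ are then bounded on the required side. ∎

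Entropies of fractional order need a single-valued angle. The curvature term controls the cost of the necessary cuts.

**Lemma 5.2.** *Let $U\Subset\Omega_R$ be a flat disc on which $0<\lambda\le b\le\lambda'$. There is a finite union of arcs $\mathcal A$ such that the angle of $u$ has a smooth determination on $U\cap\{|\ell|<3\}\setminus\mathcal A$, and*
$$\int_{\mathcal A\cap U\cap\{|\ell|\le2\}}q\,d\mathcal H^1\le C(\lambda,\lambda')\,(1+I^\varepsilon_{\lambda/2}).$$

*Proof.* Approximate $b$ in $C^2$ by a Morse function $\tilde b$ that agrees with $b$ near the boundary. Its critical points are minima and saddles. After a small perturbation of $-\nabla\tilde b$ away from its zeros, no trajectory joins two saddles [20].

Form a graph whose vertices are the minima. Each saddle gives an edge, made of its two descending separatrices. This graph has no cycle. Indeed, at the highest saddle of a cycle, one ascending direction would enter the enclosed region, and $\tilde b$ would have a maximum there.

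Choose a root in each tree. Cut from each saddle along the separatrix leading away from the root. Also cut along a trajectory from $\partial\Omega_R$ to each root. A loop in $U$ that avoids the cuts encloses only pairs of critical points with opposite indices. So $\nabla\tilde b$ has a single-valued angle off the cuts.

On $\{|\ell|<3\}$ the speed is bounded below for fixed $\varepsilon$. Hence, for a close enough approximation, $u$ has a single-valued angle there too, and $q\,d\mathcal H^1\le4|d\tilde b|$ along the cuts.

The number of cuts crossing level $l$ is the number of minima below $l$ minus the number of saddles below $l$. This is the Euler characteristic $\tilde N(l)$ of $\{\tilde b<l\}$, and $2\pi\tilde N\le\tilde{\mathcal T}+2\pi$. Finally, for continuous $\zeta$,
$$\int\zeta\,\tilde{\mathcal T}\,dl=-\int\zeta(\tilde b)\,\tilde q\operatorname{div}\tilde e\ \longrightarrow\ \int\zeta\,\mathcal T\,dl$$
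by dominated convergence. Take $\zeta\ge0$ equal to one near $[\lambda,\lambda']$ and supported in $(3\lambda/4,\lambda'+1)$. ∎

**Lemma 5.3.** *Consider viscous solutions with $\varepsilon\to0$, where $R$ and the data may vary within the bounds fixed in Section 3. Suppose that $b^\varepsilon\to b$ locally uniformly and that $\limsup I^\varepsilon_\lambda<\infty$ for each $\lambda>0$. Then, along a subsequence, $u^\varepsilon\to u=-\nabla b$ and $Q^\varepsilon\to|u|$ a.e. in $\{b>0\}$. If $\mathfrak D$ is the weak limit of $D$, then in the interior of this set, away from the vertex,*
$$|\operatorname{div}T(u)|\le C(\mathfrak D+r/b). \tag{5.5}$$

*Proof.* We work on a flat disc compactly contained in $\{b>0\}$. For a cutoff $\phi$, integration by parts gives
$$\int\phi^2|\nabla u|^2\le2\int\phi^2(\operatorname{div}u)^2+C\int|\nabla\phi|^2 .$$
So by (5.2) the quantity $\Gamma=|\nabla u|+\Gamma_0$ satisfies
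$$\varepsilon\int\phi^2\Gamma^2\le C\int\phi^2D+o(1). \tag{5.6}$$

Fix a rational $n\ge1$, and take $\theta$ from Lemma 5.2. Evaluate $X=X_n$, $Y=Y_n$ and $a=a_n$ at $Q$, and set
$$S=e^{in\theta}(Xu-iYu^\perp),\qquad A=e^{in\theta}a,\qquad W=ne^{in\theta}(iXu^\perp-Yu).$$
Since $u$ is a gradient, $u\cdot\nabla\theta=u^\perp\cdot\nabla\log q$. Also
$$u^\perp\cdot\nabla\theta=r^{-1}\operatorname{div}(ru)-u\cdot\nabla\log(rq).$$
Together with (4.1), these identities give $\operatorname{div}S=A\operatorname{div}(ru)+W\cdot\nabla\ell$.

Let $\Xi(\ell)$ be a cutoff equal to one for $|\ell|\le1$ and to zero for $|\ell|\ge2$. Put $S^\varepsilon=\Xi\,(S-\varepsilon A\nabla s-\ell W)$. Off the cuts,
$$\operatorname{div}S^\varepsilon=\Xi A(rf-\varepsilon s)-\varepsilon\nabla(\Xi A)\cdot\nabla s-\ell\operatorname{div}(\Xi W)+S\cdot\nabla\Xi. \tag{5.7}$$

On the support of $\Xi$ we have $q\asymp Q$, $Q|\ell|\le C|q-Q|$ and $|X|+|Y|\le CQ$. Furthermore,
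$$|\nabla\log Q|\le C\Gamma_0,\qquad Q(|\nabla\theta|+|\nabla\ell|)\le C\Gamma,\qquad |\nabla a|\le CQr^{(\gamma-3)/2}\Gamma_0 .$$
From (4.3) and $X=ra-nY$ we get $|\nabla X|+|\nabla Y|\le CQ\Gamma_0$. Hence
$$|\nabla(\Xi A)|\le Cr^{(\gamma-3)/2}\Gamma,\qquad |\ell\operatorname{div}(\Xi W)|+|S\cdot\nabla\Xi|\le C|q-Q|\,\Gamma .$$
The last three terms in (5.7) are thus bounded by $C(\varepsilon\Gamma^2+D)$. The first term is bounded.

For $n=1$ there is no jump across the cuts. For $n>1$, Lemma 3.1 and (4.3) give $\varepsilon|A\nabla s|\le CQ^nr^{(\gamma-3)/2}s\le C_nQ$. The jump of $S^\varepsilon$ is then at most $C_nq$, and Lemma 5.2 controls it. So $\operatorname{div}S^\varepsilon$ is locally bounded in the space of measures.

By (5.2), $S^\varepsilon-\Sigma_n(Q,\theta)\to0$ in $L^2_{loc}$. Here $\theta$ is chosen as any measurable angle of $u$ on $\{|\ell|\ge3\}$. For $n=0$ the same two properties hold with $S^\varepsilon=ru-\varepsilon\nabla s-iu^\perp$.

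Murat's lemma [17] now shows that $\operatorname{div}\Sigma_n(Q,\theta)$ is precompact in $H^{-1}_{loc}$. By the div–curl lemma [21], the Young measure of $(Q,\theta)$ satisfies (4.4) almost everywhere. Proposition 4.1 and $q-Q\to0$ give the convergence. Finally, (5.5) follows from (5.6) and (5.7) with $n=1$, where $a=2Q$. ∎

## 6. Limit process

### 6.1. The limit $\varepsilon\to0$

Fix $R$. By Lemmas 3.1, 5.1 and 5.3 we can pass to the limit along a subsequence. We replace the limit $b$ by its positive part and set $\rho=b^{2\beta}r(q)$, with $\rho=0$ where $b=0$. Then $|\nabla b|\le1$ and $b=R$ on $\partial\Omega_R$. Consequently
$$d:=b-\bar b\ge0,$$
and $d$ is nonincreasing along each ray from the vertex.

Test the second equation of (3.1) with $b^{2\beta+1}\eta$, first for $\eta$ supported in $\{b>0\}$. The factor $b^{2\beta}$ allows us to remove this restriction in the limit. We obtain a function $0\le\mathsf j\le R\rho_0$ on the boundary such that
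$$\int_{\Omega_R}\rho\,(2\eta+b\nabla b\cdot\nabla\eta)=\oint\mathsf j\,\eta\quad\text{for all Lipschitz }\eta. \tag{6.1}$$

Next take $\zeta=(b-\lambda)_+$ in (5.3), and put $I_\lambda=\limsup I^\varepsilon_\lambda$. For $y\le\frac12$ we have $r\mu=y/(2\beta-2)+O(y^{1+\alpha})$, and for small $q$ we have $\mu f>0$. Therefore, where $b>\lambda$,
$$q^2(1-r\mu)+(b-\lambda)r\mu f\ge1-\frac{1+\kappa}2\,\frac{\lambda y}b-Cy^{1+\alpha}.$$
For $\lambda\ge\|g\|_\infty$,
$$|\{\lambda<\bar b<R\}|=(R-\lambda)\Big(\omega R+\int g\,d\vartheta\Big)-\frac\omega2(R-\lambda)^2 .$$
For smaller $\lambda>0$ the two sides differ by at most $C$. Combining these facts with (5.4), Fatou's lemma and the lower bounds for $\mathcal T$, we find for $0<\lambda<R$
$$\begin{aligned}I_\lambda+|\{\bar b\le\lambda<b\}|\le{}&\frac{1+\kappa}2\int_{b>\lambda}\frac{\lambda y}b+E_0+C\int_{b>\lambda}y^{1+\alpha}\\&+C\Big(\frac\lambda R+(1+\lambda)^{-2\alpha}\Big)+L(\lambda),\end{aligned} \tag{6.2}$$
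where
$$L(\lambda)=\frac\omega2(\min b-\lambda)_+^2+\frac{(\omega-2\pi)_+}2\,(b(0)-\lambda)_+^2 .$$

### 6.2. Estimates independent of $R$

Write $\hat\xi=\xi/|\xi|$, $b_{rad}=\hat\xi\cdot\nabla b$ and $b_{ang}=\hat\xi^\perp\cdot\nabla b$.

**Lemma 6.1.** *We have $0\le d\le C$, and $I_\lambda\le C$ for every $\lambda>0$. For $C\le\lambda<R$,*
$$\int_{b\le\lambda}\rho\le\frac{\lambda^2}2\Big(1+\frac CR\Big)\int\rho_0\,d\vartheta,\qquad \int d\big|_{\bar b=\lambda}\,d\vartheta\le\frac C\lambda, \tag{6.3}$$
$$(\lambda-C)\int_{\bar b>\lambda}\frac{y+|\nabla b-\hat\xi|^2}{2|\xi|}\le\frac{1+\kappa}2\int_{b\ge\lambda}\frac{\lambda y}b+E_0+C\Big(\frac\lambda R+\lambda^{-2\alpha}\Big). \tag{6.4}$$

*Proof.* Taking $\eta=\max(b,\lambda)^{-2}$ in (6.1) gives the first inequality of (6.3), for all $0<\lambda\le R$. Since $b\ge\bar b$, the set $\{b\le2\lambda\}$ has area at most $C(1+\lambda)^2$. Hölder's inequality then yields
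$$\int_{\lambda\le b\le2\lambda}y^m\le C\lambda^{2-2m}\qquad(\lambda\ge1,\ 0<m\le\beta). \tag{6.5}$$
Thus the right side of (6.2) is at most $C+L(\lambda)$, and $\int_{b>\lambda}y^{1+\alpha}\le C\lambda^{-2\alpha}$ for $\lambda\geq 1$.

Let $b_*=\min b$. It is attained within distance $b_*+C$ of the vertex, so $b(0)\le2b_*+C$. If $b_*>0$, let $\lambda\uparrow b_*$ in (6.2). This gives
$$\frac\omega2b_*^2\le\frac{(\omega-2\pi)_+}2b_*^2+C(1+b_*).$$
Hence $b_*$ and $b(0)$ are bounded. It follows that $d\le C$ and $I_\lambda\le C$, and that $L(\lambda)=0$ for $\lambda\ge C$.

On each ray, $\{\bar b\le\lambda<b\}$ contains an interval of length $d|_{\bar b=\lambda}$ ending at $|\xi|=\lambda+g$. This length is the integral of
$$1-b_{rad}=\tfrac12\big(y+|\nabla b-\hat\xi|^2\big)$$
over the rest of the ray. So (6.2) gives (6.4) and the second inequality of (6.3). ∎

It remains to show that mass cannot change its polar angle far from the vertex. For this we use Serre's compensated integrability inequality [19]. If $S$ is a bounded, compactly supported field of positive semidefinite symmetric $2\times2$ matrices, and $\operatorname{div}S$ is a finite measure, then
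$$\int\det S\le C\|\operatorname{div}S\|_{\mathcal M}^2. \tag{6.6}$$

**Lemma 6.2.** *There is $\alpha_1=\alpha_1(\gamma)>0$ such that, for $\lambda\ge C$,*
$$\int_{\lambda\le b\le2\lambda}\rho\,|b_{ang}|\le C\lambda^{2-\alpha_1}.$$

*Proof.* Let $\mathcal S=\{\lambda/2\le b\le4\lambda\}$. By (6.3), $r$ has integral at most $C\lambda^{2-2\beta}$ over $\{\lambda/4\le b\le8\lambda\}$. Test (6.1) with $\eta=\min(l,(\lambda'+l-b)_+)$, where $\lambda'+l\le R$. This gives the slab estimate
$$\int_{\lambda'<b<\lambda'+l}rq^2\le Cl\,\lambda^{1-2\beta}\qquad(\lambda/4\le\lambda'<\lambda'+l\le8\lambda). \tag{6.7}$$

Put $\tau=\lambda^{-2\alpha_1}$ and $\delta=\tau^{\beta+5}$. We choose $\alpha_1$ so small that $2\alpha_1(\beta+8)\le1$ and $2\alpha_1(\beta+5)<2\beta-2$.

Consider a Lebesgue point of $r$ in $\mathcal S$ with $b\le R-1$ and $y>\tau$. There $r>\delta$, while the mean of $r$ over a ball of radius between $1/100$ and $1$ is less than $\delta$. Let $B_l$ be the largest ball of radius at most one, centered at this point, on which the mean equals $\delta$. The mean over $B_{10l}$ is then at most $\delta$. Call the ball *good* if $\mathfrak D(B_{10l})\le\delta l$, and *bad* otherwise.

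For a good ball, apply (6.6) to $T$ times a cutoff. By (5.5),
$$\int_{B_{5l}}p^2\le C\Big(\mathfrak D(B_{10l})+\frac1l\int_{B_{10l}}r\Big)^2\le C\delta\int_{B_l}r .$$
On $\{y>\tau\}$ we have $r\le C\tau^{-\beta-2}p^2$. By Vitali's lemma, the integral of $r$ over the centers of good balls is therefore at most $C\delta\tau^{-\beta-2}\lambda^{2-2\beta}$.

Since $I_1\le C$, Vitali's lemma covers the centers of bad balls by balls whose radii sum to at most $C/\delta$. On each of these balls, and on the strip $\{b>R-1\}$, we use (6.7). Altogether,
$$\int_{\mathcal S\cap\{y>\tau,\ q>\tau\}}\rho\le C\tau^{-2}\lambda^{2}\Big(\delta\tau^{-\beta-2}+\frac1{\delta\lambda}\Big)\le C\tau\lambda^2. \tag{6.8}$$

Now let $\Upsilon\ge0$ be a cutoff equal to one on $[1,2]$ and supported in $[\frac12,4]$. The function $\eta=d\,\Upsilon(b/\lambda)$ is bounded and vanishes on the boundary. Also $\nabla d=\nabla b-\hat\xi+O(1/\lambda)$ on its support. So (6.1) gives
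$$\int\rho\,b\,\Upsilon(b/\lambda)\,(q^2-b_{rad})\le C\lambda^2 .$$
Because $2(q^2-b_{rad})=|\nabla b-\hat\xi|^2-y$, we have pointwise
$$b_{ang}^2\le2(q^2-b_{rad})+3\tau+C\,1_{\{y>\tau,\ q>\tau\}} .$$
With (6.8), this yields $\int_{\lambda\le b\le2\lambda}\rho\,b_{ang}^2\le C\tau\lambda^2$. The Cauchy–Schwarz inequality finishes the proof. ∎

Let $W\in C_c^\infty(0,\infty)$ and $\phi\in C^\infty(\mathbb R/\omega\mathbb Z)$ be nonnegative. In (6.1) take
$$\eta=\Theta(b)\phi(\vartheta),\qquad \Theta(b)=b^{-2}\int_0^{b/\lambda}lW(l)\,dl .$$
Then $2\Theta+bq^2\Theta'\ge q^2\lambda^{-2}W(b/\lambda)$. The term containing $\phi'$ is estimated by Lemma 6.2 on dyadic shells. For large $\lambda$ we obtain
$$\frac1{\lambda^2}\int\rho q^2\,W(b/\lambda)\,\phi\le\Big(1+\frac CR\Big)\int_0^\infty lW\,dl\int\rho_0\phi\,d\vartheta+C_{W,\phi}\lambda^{-\alpha_1}. \tag{6.9}$$

### 6.3. The limit $R\to\infty$ and the initial data

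Approximate the data by smooth data with the same bounds, so that $g_k\to g$ in $H^1$ and $0<\rho_{0,k}\to\rho_0$ a.e. Let $R_k\to\infty$.

For each $k$, choose $\varepsilon_k\le1/k$ so small that $I^{\varepsilon_k}_{1/k}\le C$. We also require the viscous solution to be within $1/k$ of its limit from Section 6.1, uniformly for $b_+$ and in $L^1(\{b>1/k\})$ for $u$. Lemma 5.3 applies to this diagonal sequence.

The limit $b$ satisfies $0\le b-\bar b\le C$. The pair $\varphi=-b^2/2$, $\rho=b^{2\beta}r$ satisfies condition 1 of Definition 2.1, by (6.1). The estimates (6.3), (6.4), (6.5) and (6.9) hold with $R=\infty$. For (6.4) we use that the tails on its right side are uniformly small, by (6.5).

To verify condition 2, set $\lambda=1/t$ and
$$\rho^\lambda(x)=\rho(\lambda x),\qquad V^\lambda(x)=\big(b(\hat\xi-\nabla b)\big)(\lambda x),\qquad d^\lambda(x)=d(\lambda x).$$
The functions $d^\lambda$ are bounded, and they tend to zero in $L^1_{loc}$ by (6.3). A direct computation gives
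$$\Phi(t)=|x|(g-d^\lambda)-\tfrac t2(g-d^\lambda)^2,\qquad \nabla\Phi(t)=V^\lambda+(g-d^\lambda)\hat x .$$
In particular, $\Phi(t)\to\Phi_0$ in $L^1_{loc}$. By (6.4),
$$\int_{|x|<l}|V^\lambda|^2\le C(l+t)^2. \tag{6.10}$$
So $V^\lambda\rightharpoonup g'\hat x^\perp$ in $L^2_{loc}$.

Take any sequence $\lambda\to\infty$ along which $\rho^\lambda$ generates a Young measure, with averages $\langle\cdot\rangle$. Since $y(\lambda x)\to0$ locally in measure, (6.9) implies $\langle\rho\rangle\le\rho_0$ a.e.

The functions $(\rho^\lambda)^{\gamma-1}$ are bounded in $L^\beta_{loc}$, hence locally equi-integrable. Rescale (6.4), using $y=\rho^{\gamma-1}/b^2$. For every compact set $\mathcal K\subset\{|x|>1\}$ we get
$$\limsup\int_{\mathcal K}\frac{|V^\lambda|^2}{|x|^3}\le\int_{|x|>1}\frac{g'^2-\kappa\big(\rho_0^{\gamma-1}-\langle\rho^{\gamma-1}\rangle\big)}{|x|^3}.$$
By Jensen's inequality, $\langle\rho^{\gamma-1}\rangle\le\rho_0^{\gamma-1}$. Weak lower semicontinuity on the left therefore forces equality in Jensen's inequality, as well as strong convergence of $V^\lambda$. By strict concavity, $\rho^\lambda\to\rho_0$ locally in measure on $\{|x|>1\}$.

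The sequence was arbitrary, so scaling extends both conclusions to $\{x\ne0\}$. With (6.10) we conclude that $\nabla\Phi(t)\to\nabla\Phi_0$ in $L^2_{loc}$. Finally, (6.3) gives
$$\limsup\int_{|x|<l}\rho^\lambda\le\int_{|x|<l}\rho_0 .$$
By Scheffé's lemma, $\rho(t)\to\rho_0$ in $L^1_{loc}$. This proves condition 2.

### 6.4. Limit in the entropy inequality

The only delicate term in (5.1) is the curvature term.

**Lemma 6.3.** *Let $b_k$ be smooth, uniformly Lipschitz functions on a planar open set, with $\Delta b_k>0$ at their critical points. Suppose that $u_k=-\nabla b_k\to u$ in $L^1_{loc}$, where $u\cdot\mathbf e\ge c>0$ for a constant vector $\mathbf e$. Suppose also that*
$$\operatorname{div}J_k+q_k\operatorname{div}e_k\ge F_k,$$
*with $J_k\to J$ and $F_k\to F$ in $L^1_{loc}$. Then $\operatorname{div}(J+\theta u^\perp)\ge F$.*

*Proof.* We may work in a rectangle, with $\mathbf e=(1,0)$, $b_k\to b$ uniformly and $u_k\to u$ a.e. Then $(b,\xi_2)$ are local bi-Lipschitz coordinates. Let $\psi\ge0$ be smooth with small support. Consider a thin strip $\Pi=\{a<\xi_2<a'\}$ such that $u_k\to u$ a.e. on its two edges.

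By the coarea formula, $\int_\Pi\psi(b_k)q_k\operatorname{div}e_k$ is the integral, against $\psi(l)\,dl$, of the total turning of $\{b_k=l\}\cap\Pi$. Closed components contribute $-2\pi$, because $b_k$ has no local maximum. Each other component is a simple arc ending on the edges. Closing it outside $\Pi$ and applying the theorem of turning tangents shows that its turning is bounded by an absolute constant.

Let $N_k(l)\ge2$ be the number of endpoints. If $N_k(l)=2$, there is just one arc, and its turning is the difference of the principal angles of $u_k$ at its ends. Moreover,
$$\int\psi N_k\,dl=\int_{\text{edges}}\psi(b_k)|\partial_1b_k|\,d\xi_1\to2\int\psi\,dl .$$
Hence the levels with $N_k>2$ are negligible, and
$$\limsup\int_\Pi\psi(b_k)q_k\operatorname{div}e_k\le\Big[\int\psi(b)\,\theta u_1\,d\xi_1\Big]_{\xi_2=a}^{\xi_2=a'} .$$
The integrals on the left are uniformly bounded above.

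Averaging in $(a,a')$ proves the asserted inequality for test functions $\psi(b)\tilde\psi(\xi_2)$, where $\tilde\psi$ runs through the translates of an approximate identity. Positive combinations of these approximate every nonnegative test function in $W^{1,1}$. ∎

Along our diagonal sequence, $J\to(r\mu-1)u$ in $L^1_{loc}(\{b>0\})$. Apply Lemma 6.3 to (5.1), with $F_k=\min(\mu(rf-\varepsilon s),m)$, and then let $m\to\infty$. This gives condition 3.

Finally, consider an approximate jump point with nonzero mass flux. There $b>0$. Orient the normal $\mathbf n$ in the direction of the flux, with the upstream side labelled $-$. The jump relations give
$$u_\pm=v_\pm\mathbf n+w\mathbf n^\perp,\qquad \mathsf f(v_-)=\mathsf f(v_+)>0,\qquad \mathsf f(v)=v(1-w^2-v^2)^\beta .$$

Blow up at this point, choosing at each scale a sufficiently late term of the viscous sequence. The lower bound for the right side of (5.1) tends to zero under this rescaling. So Lemma 6.3 applies with $\mathbf e=\mathbf n$ and $F=0$. It shows that the jump of $\mu\mathsf f-v-w\theta$ is nonnegative.

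The derivative of this expression in $v$ is $\mu\mathsf f'$. Integrating by parts, we obtain
$$-\int_{v_-}^{v_+}\big(\mathsf f(v)-\mathsf f(v_-)\big)\,\partial_v\mu\,dv\ge0 .$$
The integrand is positive between $v_-$ and $v_+$, because $\mathsf f$ is strictly log-concave and $\partial_v\mu>0$. Hence $v_+<v_-$, and so $\rho_+>\rho_-$. This is condition 4, and the proof of Theorem 2.1 is complete. ∎
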